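\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
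\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\title{Motivic absolute purity without finiteness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the motivic sphere spectrum, with integral coefficients, is pure for every regular closed immersion whose source satisfies a Jacobian criterion for regularity over $\Z$. There is no noetherian or coherence hypothesis. The source may be a regular noetherian scheme (this case is D\'eglise's absolute purity conjecture), the spectrum of any valuation ring, any perfect scheme, or any scheme with flat cotangent complex over one of these. Purity for $\mathbf{MGL}$, $\mathbf{H}\Z$, homotopy K-theory and \'etale cohomology follows in the same generality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
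\tableofcontents

\section{Introduction}

\subsection{Absolute purity for noetherian schemes}
Let $i:Z\to X$ be a closed immersion of codimension $c$ between regular noetherian schemes, and let $n$ be invertible on $X$. Gabber proved Grothendieck's conjecture that $i^!\Z/n\simeq\Z/n(-c)[-2c]$ in \'etale cohomology (\cite{Fuj}, \cite[Exp.~XVI]{ILO}). In motivic homotopy theory, D\'eglise, Jin and Khan \cite[\S4.3]{DJK} attach to a smoothable lci morphism $f:Z\to X$ and to $E\in\SH(X)$ a map
\begin{equation}\label{eq:pur}
f^*E\otimes\Th(L_f)\longrightarrow f^!E,
\end{equation}
and $E$ is called \textbf{$f$-pure} when this map is invertible. D\'eglise \cite[Conjecture~B]{Deg} conjectured that the sphere spectrum $\one$ is $i$-pure for every $i$ as above. Earlier results include the following.
\begin{itemize}
\item The conjecture holds in equal characteristic, and it holds rationally (\cite{DFJK}).
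\item Its analogue holds for $\KGL$ (\cite[Thm.~13.6.3]{CD}) and for Hermitian K-theory (\cite{CHN}).
\item The spectrum $\one[\eta^{-1}]$ is pure for closed points of Dedekind schemes (\cite{Ron}).
\item Jin \cite{Jin} proved the conjecture after inverting the primes which are not invertible on $X$. This is the result closest to ours, and our starting point.
\end{itemize}

\subsection{Beyond noetherian schemes}
Valuation rings and perfect rings often behave like regular rings, but purity for them does not follow from the noetherian case by passing to a limit. The perfection of a nodal curve is not normal, so it is not a filtered colimit of regular rings. For valuation rings, being such a colimit is a form of the local uniformization problem. One result in this direction is due to Antieau, Mathew and Morrow \cite[Prop.~5.5]{AMM}. They prove d\'evissage in K-theory for $\Spec R/p\to\Spec R$, when $R$ is a $p$-torsion-free $W(A)$-algebra, $A$ is perfect, and $R/p$ is smooth over $A$.

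We remove from Jin's theorem both the inversion of primes and the noetherian hypothesis. Regularity is replaced by the following Jacobian criterion.

\begin{definition}\label{def:cr}
Write a ring $A$ as $\cO/J$, where $\cO$ is a polynomial ring over $\Z$ in any set of variables. For $x\in\Spec A$, let $\mathfrak n_x$ be the maximal ideal of the local ring of $\cO$ at $x$. We call $A$ \textbf{conormally regular} if
\begin{enumerate}
\item[(R1)] the $A$-module $J/J^2$ is flat and Mittag-Leffler (for example, projective);
\item[(R2)] the map $J/J^2\otimes_A\kappa(x)\to\mathfrak n_x/\mathfrak n_x^2$ is injective for every $x$.
\end{enumerate}
A scheme is conormally regular if its local rings are.
\end{definition}

A noetherian ring is conormally regular exactly when it is regular. All valuation rings and all perfect $\mathbb F_p$-algebras are conormally regular, and the property ascends along any map whose cotangent complex is a flat module in degree $0$. See Lemma~\ref{lm:ascent} and Proposition~\ref{prop:examples}. Here is our main result.

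\begin{theorem}\label{thm:main}
Let $f:Z\to X$ be a smoothable lci morphism of quasi-compact quasi-separated schemes, for instance a regular closed immersion. If $Z$ is conormally regular, then the sphere spectrum $\one_X$ is $f$-pure.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $i:Z\to X$ be a regular closed immersion of codimension $c$ between quasi-compact quasi-separated schemes, with $Z$ conormally regular.
\begin{enumerate}
\item Every object of the localizing subcategory of $\SH(X)$ generated by the dualizable objects is $i$-pure. This applies to $\mathbf{MGL}$, $\mathbf H\Z$ and $\KGL$. In particular there is a fiber sequence $KH(Z)\to KH(X)\to KH(X\setminus Z)$.
\item If $n$ is invertible on $X$, the \'etale sheaf $\mathcal H^q_Z(\Z/n)$ is $i_*\Z/n(-c)$ for $q=2c$, and is zero for $q\ne2c$.
\end{enumerate}
\end{corollary}

For example, the theorem applies to $\Spec R/t\to\Spec R$ whenever $t$ is a nonzerodivisor and $R/t$ is a valuation ring or a perfect ring. This covers $\Spec A\to\Spec W(A)$ for $A$ perfect, and $\Spec\cO_K\to\Spec A_{\inf}$ for a perfectoid field $K$. The noetherian case is D\'eglise's conjecture; we do not assume it, and we prove it along the way.

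The Mittag-Leffler condition cannot be removed (Example~\ref{ex:ML}). We do not know whether every coherent ring of finite weak dimension is conormally regular, and we claim nothing for such rings in general.

\subsection{Proof strategy}
Blowing up reduces the theorem to a divisor $t=0$. The proof then has two parts.

The first part (Sections~\ref{sec:princ}--\ref{sec:ft}) treats schemes of finite type over $\Z$. As in \cite{ILO} and \cite{Jin}, we descend from a model by means of a trace. Those papers use alterations, which forces one to invert their degree. We use modifications instead, and allow them to be singular complete intersections. Theorem~\ref{thm:princ} constructs enough of them, by an induction on degrees modelled on MacLane's key polynomials \cite{Mac} and on cell decomposition \cite{Den}. Proposition~\ref{prop:section} shows that every class defined for $t\neq0$ extends with logarithmic poles to some modification. Its proof adapts Ayoub's rigid analytification \cite{Ayo2} and an argument of \cite[\S4]{EHIK}.

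The second part (Sections~\ref{sec:rings} and~\ref{sec:gen}) removes the finiteness assumption. Present $R$ by equations $h=0$. By Milnor excision, a class on $R[1/t]$ extends near $t=0$ to a tube $|h|\leqslant|t|^N$. We cannot control such thin tubes. However, Proposition~\ref{prop:approx} shows that each of them receives a map from a tube $|g|\leqslant|t|$ inside a regular scheme of finite type. Proposition~\ref{prop:tube} computes the cohomology of these tubes, for arbitrary $g$, from purity for the family of hypersurfaces $t=\sum\lambda_kg_k$. This is a Radon transform argument, in the spirit of \cite{Ver} and \cite{Bei}.

\section{Notations and preliminaries}

\subsection{}
All schemes are quasi-compact and quasi-separated. A regular closed immersion is locally defined by a Koszul-regular sequence. A smoothable lci morphism is a regular closed immersion followed by a separated smooth morphism. We write $E_{|Y}$ for a pullback and $E\langle n\rangle=E(n)[2n]$. The Thom spectrum $\Th(\xi)$ depends, up to isomorphism, only on the class of $\xi$ in $K_0$.

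We freely use the six functors (\cite{Ayo1}, \cite{CD}, \cite[App.~C]{Hoy}). The category $\SH(X)$ is compactly generated. For a cofiltered limit $X=\lim X_\alpha$ with affine transition maps, the category of compact objects of $\SH(X)$ is the colimit of those of the $\SH(X_\alpha)$. We refer to this as continuity.

\subsection{}
For a $\Z[t]$-scheme $X$, put $X_0=V(t)$ and let $j:X^\circ\to X$ be its complement. Let $\bL_X$ be the pullback to $X$ of the compact object $j_*\one\in\SH(\Spec\Z[t])$. We consider the exchange map and the object
\[
\gamma_X:\bL_X\to j_*\one,\qquad \Psi_X=(j_*\one)_{|X_0}.
\]
An ideal of $\cO_X$ is \textbf{admissible} if it is of finite type and contains a power of $t$. An admissible blow-up is the blow-up of such an ideal. These are stable under composition (\cite[Tag 080L]{Stacks}).

\begin{lemma}\label{lm:red}
\begin{enumerate}
\item If $X$ is $t$-torsion-free, then $\one$ is pure for $X_0\to X$ if and only if $\gamma_X$ is invertible.
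\item Let $i:Z\to X$ be a regular closed immersion. If $\one$ is pure for the exceptional divisor in the blow-up of $Z$, then it is $i$-pure.
\end{enumerate}
\end{lemma}
\begin{proof}
The question is local, so let $Z$ be defined by a Koszul-regular sequence $s:X\to\A^c_\Z$. The map \eqref{eq:pur} is compatible with Tor-independent base change, and is invertible for the zero section of $\A^c_\Z$ (\cite{DJK}). It is therefore identified with the exchange map $(0^!\one)_{|Z}\to i^!\one$. By localization, this map is invertible if and only if the direct image of $\one$ from $\A^c\setminus0$ commutes with base change along $s$. This gives (1). The blow-up of $Z$ is the pullback of the blow-up of $0\in\A^c_\Z$, so (2) follows from (1) by smooth and proper base change.
\end{proof}

\begin{lemma}\label{lm:milnor}
Let $R'\to R$ be a surjection of $t$-torsion-free $\Z[t]$-algebras whose kernel is $t$-divisible. Then $R'/t=R/t$, and $\Psi_{R'}\to\Psi_R$ is invertible.
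\end{lemma}
\begin{proof}
The kernel is also an ideal of $R'[1/t]$, so $R'$, $R'[1/t]$, $R$, $R[1/t]$ form a Milnor square. By \cite[Thm.~1.1]{EHIK}, $\SH$ takes Milnor squares to cartesian squares. Hence the direct images of the four unit objects form a cartesian square in $\SH(R')$. Now restrict it to $t=0$.
\end{proof}

\subsection{}\label{num:log}
A \textbf{pair} $(Y,D)$ is a scheme with a finite family $D=(D_i)$ of effective Cartier divisors. A morphism $(Y',D')\to(Y,D)$ is a morphism of schemes together with integers $a_{ik}\geqslant0$ such that $D_i$ pulls back to $\sum_ka_{ik}D'_k$. Let $V_D$ be the total space of $\bigoplus\cO(D_i)$, with canonical section $e_D$. Let $j_D$ be the inclusion of the open subscheme where all components are invertible. Put
\[
\one_{Y,D}=e_D^*j_{D*}\one\in\SH(Y).
\]
This is the motivic analogue of the cohomology of the Kato--Nakayama space \cite{KN}. A morphism of pairs induces, functorially, a monomial map $V_{D'}\to V_D$ which respects the sections and the open subschemes. This gives coherent maps $(\one_{Y,D})_{|Y'}\to\one_{Y',D'}$.

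By relative purity, $j_{D*}\one$ commutes with base change on $Y$. Together with smooth base change and the projection formula, this gives the following facts.
\begin{enumerate}
\item[(a)] Suppose that the nonempty $D_i$ have equations $s_1,\dots,s_r$. Then $\one_{Y,D}$ is the pullback, along $s:Y\to\A^r_\Z$, of the direct image of $\one$ from $\Gm^r$. In particular, deleting empty divisors does not change $\one_{Y,D}$.
\item[(b)] If $Y$ is smooth over $\Z$ and $D$ has strict normal crossings over $\Z$, then $\one_{Y,D}$ is the direct image of $\one$ from $Y\setminus\bigcup D_i$.
\item[(c)] Call a line bundle \textbf{monomial} if it has the form $\cO(\sum n_iD_i)$ with $n_i\in\Z$. For such a bundle $L$ we have $\one_{Y,D}\otimes\Th(L)\simeq\one_{Y,D}\langle1\rangle$.
\end{enumerate}

\section{Conormally regular rings}\label{sec:rings}

\subsection{}
Let $A=\cO/J$ be as in Definition~\ref{def:cr}, and put $N_A=J/J^2$. Any two presentations are contained in a third. After a change of variables, the third is obtained from either of them by adding variables which map to zero. This adds a free summand to $N_A$ and the corresponding summand to $\mathfrak n_x/\mathfrak n_x^2$. So the definition does not depend on the presentation.

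Elements of $\mathfrak n_x$ are called \textbf{independent at $x$} if they are linearly independent in $\mathfrak n_x/\mathfrak n_x^2$. This is unaffected by adding variables. When there are finitely many variables, it is an open condition on the common zero locus of the elements.

We use the following facts from \cite[Part~II, \S2]{RG}. A flat module $M$ is Mittag-Leffler if and only if, for every finite free $F$ and $\xi\in F\otimes M$, there is a smallest submodule $F'\subset F$ with $\xi\in F'\otimes M$. Flat Mittag-Leffler modules are stable under base change, pure submodules, extensions and faithfully flat descent. Each finite subset of such a module lies in a countably generated projective pure submodule.

\begin{lemma}\label{lm:ascent}
Let $A\to A'$ be a ring map.
\begin{enumerate}
\item If $L_{A'/A}$ is a flat module in degree $0$ and $A$ is conormally regular, then so is $A'$.
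\item If $A\to A'$ is faithfully flat, $L_{A'/A}$ has Tor-amplitude in $[-1,0]$, and $A'$ is conormally regular, then so is $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a surjection $A[y]\to A'$ from a polynomial ring, with conormal module $M$, and present $A'$ by $\cO[y]$. In both cases $H_2(L_{A'/A}\otimes-)=0$, so the sequence
\begin{equation}\label{eq:JZ}
0\to N_A\otimes_AA'\to N_{A'}\to M\to0
\end{equation}
is universally exact. This proves (2).

In case (1), the map $M\to\Omega_{A[y]/A}\otimes A'$ is universally injective. So $M$, and then $N_{A'}$, is flat and Mittag-Leffler. Let $x'$ lie over $x$, and suppose that $\xi\in N_{A'}\otimes\kappa(x')$ vanishes in $\mathfrak n_{x'}/\mathfrak n_{x'}^2$. Then $\xi$ vanishes in $\Omega_{A[y]/A}\otimes\kappa(x')$, so it lies in $N_A\otimes\kappa(x')$. This space injects into $\mathfrak n_x/\mathfrak n_x^2\otimes\kappa(x')$, which injects into $\mathfrak n_{x'}/\mathfrak n_{x'}^2$. Hence $\xi=0$.
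\end{proof}

\subsection{}
A \textbf{chart} of $A$ is a map $\cO_0\to A$, not necessarily surjective, from a finitely generated polynomial ring. An \textbf{enlargement} of it is a chart obtained by adding variables. The kernel of a chart $\cO_k$ is denoted by $J_k$.

\begin{lemma}\label{lm:crit}
The following are equivalent.
\begin{enumerate}
\item The ring $A$ is conormally regular.
\item All local rings of $A$ are conormally regular.
\item The module $N_A$ is flat. Moreover every chart $\cO_0$ has an enlargement $\cO_1$, with elements $f_1,\dots,f_c\in J_1$ independent at all points of $V(J_1)$, such that $J_0\subset(f)+J_1^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{lm:ascent} gives (1)$\Rightarrow$(2).

For (1)$\Rightarrow$(3), extend $\cO_0$ to a presentation $\cO$. The image of $J_0$ lies in a countably generated projective pure submodule $M\subset N_A$. Add countably many variables mapping to zero. Then $M\oplus A^{(\N)}$ is pure in the new conormal module, and it is free by Eilenberg's swindle. The image of $J_0$ lies in the span of finitely many basis vectors. Lift these to $f_1,\dots,f_c\in J$. By (R2) they are independent at all points of $\Spec A$. The inclusion $J_0\subset(f)+J_1^2$ holds for some chart $\cO_1\subset\cO$. The closed subset of $V(f)\subset\Spec\cO_1$ where independence fails does not meet the image of $\Spec A$. So it does not meet $V(J_1)$ after enlarging $\cO_1$.

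Finally assume (2) or (3). In both cases $N_A$ is flat, using \eqref{eq:JZ} for the localizations. In both cases, for a given chart $\cO_0$, an enlargement as in (3) exists over each member $A_s$ of some principal open cover. Let $H\subset N_A$ be finite, and choose $\cO_0$ so that $H$ comes from $J_0$. Present $A_s$ using the variables of both $\cO$ and $\cO_1$. Then $N_{A_s}$ is flat and contains $(N_A)_s$ as a pure submodule. The map $f:A_s^c\to N_{A_s}$ is injective on fibers, hence universally injective, and its image contains $H$. Since $H$ is arbitrary and the $f_k$ are independent, (R2) follows.

Let $\xi\in F\otimes N_A$ have its coordinates in $H$. A submodule $F'\subset F_s$ satisfies $\xi\in F'\otimes N_A$ exactly when it contains the $c$ components of $\xi\in F_s\otimes A_s^c$. So a smallest $F'$ exists over $A_s$, and it commutes with localization. These submodules glue, which proves (R1).
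\end{proof}

\begin{proposition}\label{prop:examples}
\begin{enumerate}
\item Filtered colimits of conormally regular rings are conormally regular.
\item A noetherian ring is conormally regular if and only if it is regular.
\item Perfect $\mathbb F_p$-algebras and valuation rings are conormally regular.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Condition (3) of Lemma~\ref{lm:crit} passes to filtered colimits.

(2) A regular ring of finite type over $\Z$ is clearly conormally regular. By Popescu \cite{Pop}, every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. Conversely, the kernel of the map in (R2) is $H_2(L_{\kappa(x)/A})$, whose vanishing characterizes regularity for noetherian local rings (\cite[6.26]{And}).

(3) A perfect ring has zero cotangent complex over $\mathbb F_p$. For valuation rings we use two results of Gabber and Ramero \cite[\S6.5]{GR} on an extension of valuation rings $V\subset V'$. First, $H_n(L_{V'/V})$ vanishes for $n\geqslant2$ and is torsion-free for $n=1$; thus $L_{V'/V}$ has Tor-amplitude in $[-1,0]$. Second, if the fraction field of $V$ is algebraically closed, then $L_{V'/V}$ is a flat module in degree $0$.

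Given $V$, extend it to a valuation ring $\overline V$ of an algebraic closure of its fraction field. Let $V_0\subset\overline V$ consist of the elements algebraic over the prime field. Then $V_0$ is a filtered union of fields or discrete valuation rings. Apply Lemma~\ref{lm:ascent}(1) to $V_0\to\overline V$, and Lemma~\ref{lm:ascent}(2) to $V\to\overline V$.
\end{proof}

The next statement is our substitute for approximation by regular rings. In it, charts are polynomial algebras over $\Z[t]$, and $I_k=J_k+(t)$.

\begin{proposition}\label{prop:approx}
Let $R$ be a $t$-torsion-free $\Z[t]$-algebra such that $R/t$ is conormally regular, and let $N\geqslant1$. Every chart $\cO_0$ of $R$ has an enlargement $\cO_1$, with elements $f_1,\dots,f_c\in J_1$, such that $t,f_1,\dots,f_c$ are independent at all points of $V(I_1)$ and
\[
J_0\subset(f)+J_1I_1^N.
\]
\end{proposition}
\begin{proof}
Let $N=1$. Apply Lemma~\ref{lm:crit}(3) to the chart $\cO_0/t$ of $R/t$. This gives an enlargement with kernel $\bar J$, and elements $\bar f_k$. Lift the values of the new variables to $R$. Choose generators of $\bar J$ which include the $\bar f_k$, and view them as polynomials over $\Z$. The value of such a generator $\bar g$ in $R$ is $t$ times some element. Add a variable $w$ with this element as its value, and put $g=\bar g-tw\in J_1$. This defines $\cO_1$ and the $f_k$, and the independence is clear. We get $J_0\subset(f)+J_1^2+(t)$. Since $R$ is $t$-torsion-free, $J_1\cap(t)=tJ_1$. Hence $J_0\subset(f)+J_1I_1$.

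Suppose that $(\cO_1,f)$ works for $N$. Apply the case $N=1$ to $\cO_1$, obtaining $(\cO_2,f')$. Write $f=Mf'+e$, where $M$ is a matrix and $e$ has entries in $J_2I_2$. The $f_k$ are independent along $V(I_2)$, so $M$ has rank $c$ there. Hence there is a matrix $M'$ with $MM'\equiv1$ modulo $I_2^N$. Put $f''=f'+M'e$. Since $f''\equiv f'$ modulo $J_2I_2$, the elements $t,f''$ are independent along $V(I_2)$, and $J_1\subset(f'')+J_2I_2$. Moreover $f-Mf''=(1-MM')e$ has entries in $J_2I_2^{N+1}$. Therefore
\[
J_0\subset(f)+J_1I_1^N\subset(f'')+J_2I_2^{N+1}.\qedhere
\]
\end{proof}

\section{Principalization by complete intersections}\label{sec:princ}

\subsection{}
A \textbf{crossing pair} is a pair $(Y,D)$, with $Y$ a $t$-torsion-free $\Z[t]$-scheme of finite type, such that:
\begin{itemize}
\item the $D_i$ are nonempty and connected, and $\operatorname{div}(t)=\sum a_iD_i$ with all $a_i\geqslant1$;
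\item at every $y\in Y$, the equations $s_1,\dots,s_r$ of the $D_i$ through $y$ form a regular sequence.
\end{itemize}
The $D_i$ may be singular and nonreduced. We call the $s_i$ the \textbf{boundary equations} at $y$.

A \textbf{monomial} at $y$ is a unit times a product of powers of the $s_i$. Its exponents are well defined. An ideal is monomial if it is locally generated by one monomial; it is then the ideal of a unique divisor $\sum n_iD_i$. An element $g\in\cO_{Y,y}$ is \textbf{transversal} if it is a nonzerodivisor on $\cO_{Y,y}/(s_1,\dots,s_r)$. Units are transversal. If $g$ is transversal and $\mu,m$ are monomials, then
\begin{equation}\label{eq:divides}
\mu\mid mg\quad\Longrightarrow\quad\mu\mid m.
\end{equation}

A closed subscheme $\Sigma\subset Y_0$ is a \textbf{permissible center} if two conditions hold. At each of its points it has the form $V(s_i,s_k)$ with $i\neq k$, or $V(s_i,g)$ with $g$ transversal. And $\det N_\Sigma$ is the restriction of a monomial line bundle. The center is \textbf{combinatorial} if only the first form occurs. We equip the blow-up $\pi:Y'\to Y$ of $\Sigma$ with the family $D'$ of connected components of the exceptional divisor $E$ and of the strict transforms of the $D_i$. A \textbf{tower} is a finite sequence of such blow-ups.

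\begin{lemma}\label{lm:tower}
\begin{enumerate}
\item $(Y',D')$ is a crossing pair. If $\Sigma$ is combinatorial, transversal elements remain transversal.
\item The map $\one_{Y,D}\to\pi_*\one_{Y',D'}$ is invertible.
\item The morphism $\pi$ is projective and lci, and $[L_\pi]\in K_0(Y')$ is a difference of two monomial line bundles.
\end{enumerate}
\end{lemma}
\begin{proof}
Near a point of $\Sigma$, let $z_0,\dots,z_n$ be the boundary equations, together with $g$ in the second case. Number them so that $\Sigma=V(z_0,z_1)$. They form a regular sequence. So $Y'$ is the pullback along $z:Y\to\A^{n+1}_\Z$ of the blow-up of a coordinate subspace, with charts of the form $\cO_Y[u]/(z_0u-z_1)$. At a point of this chart, those of $z_0,u,z_2,\dots,z_n$ which vanish again form a regular sequence. The quotient of the chart by $z_0,z_2,\dots,z_n$ is $(\cO_Y/(z))[u]$. This proves (1).

On $\A^{n+1}_\Z$ and on its blow-up, the boundary divisors have strict normal crossings over $\Z$ and have the same complement. So (2) follows from \ref{num:log}(a), (b) and proper base change.

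The charts show that $L_\pi\simeq\Omega_{E/\Sigma}\simeq(\det N_\Sigma)^{-1}\otimes\cO(2E)_{|E}$. This is $L_{|E}$ for a monomial line bundle $L$, and its class is $[L]-[L(-E)]$.
\end{proof}

The next lemma is well known (\cite{Gow}, \cite{Har}); we recall the argument.

\begin{lemma}\label{lm:order}
Given finitely many monomial ideals, there is a tower with combinatorial centers after which they are totally ordered by inclusion at each point.
\end{lemma}
\begin{proof}
It suffices to treat two ideals. Let $\sum e_iD_i$ be the difference of their divisors. During this proof we do not split divisors into connected components. Say that $D_i$ and $D_k$ conflict if they meet and $e_ie_k<0$. The size of the conflict is the pair $(|e_i|,|e_k|)$ in decreasing order, and sizes are ordered lexicographically. Blow up $D_i\cap D_k$ for a conflict of maximal size. This removes that conflict. The exceptional divisor has coefficient $e_i+e_k$, and it only meets divisors which met both $D_i$ and $D_k$. So its conflicts have smaller size, and the process stops.
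\end{proof}

\begin{proposition}\label{prop:curve}
Let $A$ be a finitely generated polynomial ring over $\Z[t]$, let $S\subset A[x]$ be finite, and let $N\geqslant1$. There are a finite set $S_0\subset A$ and an integer $N_0$ with the following property. Let $B$ be a crossing pair over $A$ on which $(c,t^{N_0})$ is monomial for all $c\in S_0$. Then there is a tower over $\A^1_B$ on which $(Q,t^N)$ is monomial for all $Q\in S$.
\end{proposition}
\begin{proof}
\emph{Step 1: the list of polynomials.}
Let $n\geqslant1$ bound the degrees in $S$, and put $S_n=S$, $N_n=N$. We construct finite sets $S_k$ of polynomials of degree $\leqslant k$, and integers $N_k$, by descending induction. For $Q\in S_k$ with $k\geqslant1$, let $c$ be its coefficient of $x^k$. Put $c$ and $Q-cx^k$ into $S_{k-1}$. If $c\neq0$, then for each $F\in S_l$ with $l\geqslant k$, repeated Euclidean division gives
\begin{equation}\label{eq:expand}
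c^aF=\sum_iR_iQ^i,\qquad\deg R_i<k.
\end{equation}
Choose one exponent $a$ for all such $Q$ and $F$. Put all the $R_i$ into $S_{k-1}$, and let $N_{k-1}=(a+1)N_k$. At the end, add to $S_0$ the coefficients of all the polynomials obtained. We regard the $S_k$ as disjoint, and write $\mathfrak a_Q=(Q,t^{N_k})$ for $Q\in S_k$. If $\mathfrak a_Q$ is monomial at a point, then there either $Q$ is a monomial generating it, or $t^{N_k}\mid Q$.

Call $F\in S_l$ \emph{ready} at a point if either $t^{N_l}\mid F$, or $F=mg$ with $g$ transversal and $m$ a monomial properly dividing $t^{N_l}$. Combinatorial blow-ups preserve readiness. We regard the elements of $S_0$ as treated. We then treat those of $S_1,S_2,\dots,S_n$ in this order, one at a time, and maintain two conditions.
\begin{enumerate}
\item[(i)] The ideals $\mathfrak a_Q$ of the treated polynomials are monomial. Together with the ideals $(t^{N_l})$, they are totally ordered at each point.
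\item[(ii)] The untreated polynomials are ready at each point.
\end{enumerate}
At the start, Lemma~\ref{lm:order} applied to $B$ gives (i). Let $F\in S_l$. At a point of $B$, either $t^{N_l}$ divides all coefficients of $F$, or one coefficient is a monomial $m$ which divides the others and properly divides $t^{N_l}$. In the second case $F/m$ has a unit coefficient. A polynomial with a unit coefficient is a nonzerodivisor over any ring, so $F/m$ is transversal. This gives (ii).

\emph{Step 2: making $\mathfrak a_Q$ monomial.}
Let $Q\in S_k$ be the next polynomial, and let $Y$ be the current crossing pair. By (ii) and \eqref{eq:divides}, at each point there is a largest monomial $m$ dividing both $Q$ and $t^{N_k}$, and the same $m$ works at nearby points. So $m$ defines a monomial ideal, and $g=Q/m$ is a global section of a monomial line bundle. Put $m'=t^{N_k}/m$ and $\mathfrak b=(g,m')$. Call the points of $V(\mathfrak b)$ \emph{bad}. They are the points where $\mathfrak a_Q$ is not monomial, and $g$ is transversal at them.

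If there is a bad point, choose $D_i$ through it which occurs in $m'$. Blow up the permissible center $D_i\cap V(g)\subset V(\mathfrak b)$. On the chart $g=s_ig'$ we have $Q=(ms_i)g'$, where $ms_i\mid t^{N_k}$ and $g'$ is transversal. Outside this chart, $Q$ is a monomial dividing $t^{N_k}$. So $Q$ is still ready. The new scheme $V(\mathfrak b)$ maps isomorphically onto $V(g,m'/s_i)$, a proper closed subscheme of the old one. By noetherian induction, finitely many such blow-ups make $\mathfrak a_Q$ monomial. All their centers lie over bad points. Over a bad point, $Q$ is now a generator of $\mathfrak a_Q$ times an equation of the strict transform of $V(g)$.

Apply Lemma~\ref{lm:order} to restore (i). If $c\ne0$, use it also to order totally, for each untreated $F\in S_l$, the monomial ideals
\[
\mu_i=\mathfrak a_{R_i}\mathfrak a_Q^i\qquad\text{and}\qquad\nu=\mathfrak a_c^at^{N_l}
\]
attached to \eqref{eq:expand}. Let $Y'$ be the result.

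\emph{Step 3: readiness is preserved.}
Let $F\in S_l$ be untreated, and let $y'\in Y'$ lie over $y\in Y$. If $y$ is not bad, only combinatorial blow-ups occurred near $y$, so $F$ is ready at $y'$.

Let $y$ be bad. Then $t^{N_k}\nmid c$ at $y$, since otherwise $\mathfrak a_Q=(Q-cx^k,t^{N_k})$ would be monomial by (i). Hence $c$ is a monomial dividing $t^{N_k}$ at $y$. In particular \eqref{eq:expand} is available, and $\nu=(c^at^{N_l})$ contains $t^{N_{k-1}}$. If $\nu$ contains all the $\mu_i$ at $y'$, then $t^{N_l}\mid F$ and we are done. Otherwise let $\mu$ be the largest of the ideals $\mu_i$ at $y'$; it properly contains $\nu$. For each $i$ with $\mu_i=\mu$, the element $R_i$ is not divisible by $t^{N_{k-1}}$ at $y$, so it is a monomial at $y$.

Write $Q=mg$ at $y$, and let $s_1,\dots,s_r$ be the boundary equations there. By the proof of Lemma~\ref{lm:tower}, the map $Y'\to Y$ is, over $\cO_{Y,y}$, the pullback of a smooth toric modification of $\A^{r+1}_\Z$ along $(s_1,\dots,s_r,g)$. Choose a toric chart containing $y'$. Divide its coordinates into the boundary equations $z$ at $y'$ and the remaining coordinates $w$. Then $s_1,\dots,s_r,g$ are monomials in $(z,w)$ with linearly independent exponent vectors.

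Each of these monomials involves some $z$. For the $s_i$ this is clear. For $g$ it holds because $g$ is divisible by the equation of the first exceptional divisor over $y$. Consequently $\cO_{Y',y'}/(z)$ is a localization of the polynomial ring
\[
\bigl(\cO_{Y,y}/(s_1,\dots,s_r,g)\bigr)[w].
\]
Let $z^\alpha$ generate $\mu$. If $\mu_i=\mu$, then by Step 2 we have $R_iQ^i=u_iz^\alpha w^{\beta_i}$ with $u_i\in\cO_{Y,y}^\times$. The $\beta_i$ are distinct, because these terms have distinct degrees in $g$. The other terms of \eqref{eq:expand} lie in $z^\alpha\cdot(z)$. So $G=c^aF/z^\alpha$ is congruent to $\sum u_iw^{\beta_i}$ modulo $(z)$. This polynomial has a unit coefficient, so $G$ is transversal. By \eqref{eq:divides}, $c^a$ divides $z^\alpha$. Thus $F=(z^\alpha/c^a)G$, and $z^\alpha/c^a$ properly divides $t^{N_l}$. This proves (ii).
\end{proof}

\begin{theorem}\label{thm:princ}
Let $P=\A^d_{\Z[t]}$. Any finite set of admissible ideals of $P$ becomes monomial on a tower over $(P,P_0)$.
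\end{theorem}
\begin{proof}
For $d=0$, the scheme $P$ is a regular surface. Blowing up closed points over $t=0$ makes the ideals invertible (\cite[Tag 0AHH]{Stacks}). The reduced divisor $t=0$ keeps strict normal crossings. So these centers are permissible, and the ideals become monomial.

In general an admissible ideal is a finite sum of ideals $(Q,t^N)$. The result follows by induction on $d$ from Proposition~\ref{prop:curve} and Lemma~\ref{lm:order}.
\end{proof}

\section{Extending classes across the boundary}

\subsection{}\label{num:M}
Let $T$ be a $t$-torsion-free $\Z[t]$-scheme. Let $\cM(T)$ be the category of pairs $(Y,D)$, where $\pi:Y\to T$ is an admissible blow-up and the $D_i$ are supported in $Y_0$. Let $G_T$ be the colimit over $Y$ of the monoids of effective Cartier divisors supported in $Y_0$. Two such divisors acquire a greatest common divisor when their intersection is blown up. So $G_T$ is the positive cone of a lattice-ordered group, and is therefore a filtered colimit of monoids $\N^r$ (\cite{EHS}). Equivalently, the category of all maps $\N^r\to G_T$ is filtered. It follows that $\cM(T)$ is cofiltered. Put
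\[
\Lambda_T=\colim_{(Y,D)\in\cM(T)^{\mathrm{op}}}\pi_*\one_{Y,D}\in\SH(T).
\]
Strict transforms make the $\cM(T)$ into a fibered category over $t$-torsion-free schemes. So there are coherent maps $(\Lambda_T)_{|T'}\to\Lambda_{T'}$ for all $T'\to T$. For an admissible blow-up $\pi:Y\to T$ we have $\Lambda_T\simeq\pi_*\Lambda_Y$. The unit $\one\to\Lambda_T$ is invertible on $T^\circ$, which gives a canonical map $\Lambda_T\to j_*\one$.

Suppose that $T$ is noetherian, and let $(Y,D)\in\cM(T)$ with $Y$ the blow-up of $I$. For large $n$, the product of $I^n$ with the ideal of $D_i$ is generated by an admissible ideal $I_i$ of $T$. So any crossing pair over $T$ on which $I$ and the $I_i$ are monomial maps to $(Y,D)$. A morphism over $T$ from a crossing pair to $(Y,D)$ is unique.

\begin{lemma}\label{lm:closed}
Let $P=\Spec C$ and $T=\Spec C/\mathfrak a$ be $t$-torsion-free and of finite type over $\Z[t]$. Put $P_N=\Spec C[\mathfrak a/t^N]$ for $N\geqslant1$; it contains $T$ as a closed subscheme. Then $\colim_N(\Lambda_{P_N})_{|T}\to\Lambda_T$ is invertible.
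\end{lemma}
\begin{proof}
Put $P_\infty=\lim P_N$, so that $\cM(P_\infty)=\colim\cM(P_N)$. The ideal of $T$ in $P_\infty$ is $\mathfrak a[1/t]$, which is $t$-divisible. So for an admissible blow-up $Y_\infty\to P_\infty$, the fiber product $Y_\infty\times_{P_\infty}T$ is $t$-torsion-free and equals the strict transform of $T$. It has the same reductions modulo all powers of $t$ as $Y_\infty$. Hence it has the same admissible ideals, and the same invertible ones. Thus $\cM(P_\infty)\simeq\cM(T)$.

Now let $(Y,D)\in\cM(P_N)$, with strict transforms $Y_M$ over $P_M$ for $M\geqslant N$. The schemes $Y_M\times_{P_M}T$ form a decreasing sequence of closed subschemes of $Y\times_{P_N}T$. Their intersection is the strict transform of $T$, so they are equal to it for large $M$. We conclude by proper base change.
\end{proof}

\subsection{}\label{num:RZ}
Let $\mathcal S$ be the category of $t$-torsion-free $\Z[t]$-schemes of finite type. For $T\in\mathcal S$, let $\widetilde T$ be the limit of its admissible blow-ups. This is a spectral space of dimension at most $\dim T$, and it surjects onto each of them. In a local ring $\cO_y$ of $\widetilde T$, every admissible ideal is principal.

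Suppose that $t$ is not a unit in $\cO_y$. Then $\mathfrak p=\bigcap t^n\cO_y$ is $t$-divisible, and $\cO_y/\mathfrak p$ is a valuation ring with fraction field $(\cO_y/\mathfrak p)[1/t]$ (\cite[Ch.~0, \S8.7]{FK}). A local \'etale extension of a valuation ring is a valuation ring with the same value group (\cite[Tag 0ASJ]{Stacks}). This has two consequences, both trivially true when $t$ is a unit.
\begin{enumerate}
\item[(a)] A local \'etale extension of $\cO_y$ has the same admissible ideals as $\cO_y$.
\item[(b)] The ring $\cO_y^h[1/t]$ is henselian local. Indeed $\mathfrak p\cO_y^h$ is an ideal of it, the quotient is a field, and being henselian depends only on the ideal as a nonunital ring.
\end{enumerate}

\begin{proposition}\label{prop:smooth}
For a smooth morphism $T'\to T$ in $\mathcal S$, the map $(\Lambda_T)_{|T'}\to\Lambda_{T'}$ is invertible.
\end{proposition}
\begin{proof}
It suffices to treat \'etale maps, and $\A^1_T\to T$ for $T$ affine.

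\emph{\'Etale maps.} By \ref{num:RZ}(a) and quasi-compactness, each admissible ideal of $T'$ becomes invertible on $Y\times_TT'$ for some admissible blow-up $Y$ of $T$. So $\widetilde{T'}=\lim Y\times_TT'$. Let $K\in\SH(T')$ be compact. A quasi-compact open $U\subset\widetilde{T'}$ comes from all sufficiently fine blow-ups. So we can form $\colim\map(K_{|U},(\one_{Y,D})_{|U})$, with the colimit taken over $\cM(T)^{\mathrm{op}}$ or over $\cM(T')^{\mathrm{op}}$. This gives two sheaves of spectra on $\widetilde{T'}$, whose global sections are $\map(K,(\Lambda_T)_{|T'})$ and $\map(K,\Lambda_{T'})$. Sheaves on a spectral space of finite dimension are hypercomplete (\cite[Thm.~3.12]{CM}), so it suffices to compare stalks.

Let $y\in\widetilde{T'}$, put $S=\Spec\cO_y$, and let $\Gamma$ be the monoid of admissible ideals of $\cO_y$. By continuity the two stalks are
\[
\colim_{D:\N^r\to G}\map(K_{|S},\one_{S,D}),\qquad G=G_T\ \text{ or }\ G=G_{T'}.
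\]
In both cases $G\to\Gamma$ is surjective by \ref{num:RZ}(a), and it preserves greatest common divisors. Divide each $\N^r$ by the basis vectors which map to zero in $\Gamma$. By \ref{num:log}(a) this does not change $\one_{S,D}$. The resulting filtered diagram of free monoids has colimit $\Gamma$: if $a,b\in G$ have the same image, then $a-\gcd(a,b)$ and $b-\gcd(a,b)$ map to zero. This diagram is therefore cofinal among all maps $\N^r\to\Gamma$. So the two stalks agree.

\emph{The affine line.} First let $T$ be an admissible blow-up of $P=\A^d_{\Z[t]}$. Consider couples $(B,Y)$, where $B$ is a tower over $P$ which dominates $T$, and $Y$ is a tower over $\A^1_B$. By Theorem~\ref{thm:princ}, Proposition~\ref{prop:curve}, Lemma~\ref{lm:order} and \ref{num:M}, any object of $\cM(T)\times\cM(\A^1_T)$ receives a map from such a couple, and such maps are unique. So the couples form a cofiltered system which computes both $\Lambda_T$ and $\Lambda_{\A^1_T}$. By Lemma~\ref{lm:tower}(2), our map is a filtered colimit of isomorphisms.

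By the \'etale case, the result also holds for open subschemes of admissible blow-ups of $P$. A general affine $T$ is closed in some $P$, and the schemes $P_N$ of Lemma~\ref{lm:closed} are such open subschemes. Apply that lemma to $T\subset P$ and to $\A^1_T\subset\A^1_P$.
\end{proof}

\begin{proposition}\label{prop:section}
For every $T\in\mathcal S$, the map $\Lambda_T\to j_*\one$ has a section.
\end{proposition}
\begin{proof}
The category $\mathcal S$ has fiber products, obtained from the usual ones by dividing by $t$-torsion. In it, admissible blow-ups are monomorphisms and are stable under pullback. Give $\mathcal S_{/T}$ the topology generated by Nisnevich covers and admissible blow-ups.

Put $\Lambda^n(T')=\map(\one,\Lambda_{T'}\langle n\rangle)$. By Proposition~\ref{prop:smooth}, the restriction of $(\Lambda^n)_n$ to smooth $T'$-schemes is the motivic spectrum $\Lambda_{T'}$. Hence the $\Lambda^n$ are $\A^1$-invariant Nisnevich sheaves with $\Lambda^n\simeq\Omega_{\PP^1}\Lambda^{n+1}$. They invert admissible blow-ups, so they are sheaves on $\mathcal S_{/T}$.

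For a smooth $T^\circ$-scheme $U$, let $U^\an$ be the presheaf $T'\mapsto\Hom_T(T'^\circ,U)$ on $\mathcal S_{/T}$. Put
\[
E^n(U)=\map(U^\an,\Lambda^n).
\]
We check that the $E^n$ form an object $E\in\SH(T^\circ)$. Note that $U\mapsto U^\an$ preserves products and fiber products.

\emph{Nisnevich descent.} It suffices to show that $(-)^\an$ takes Nisnevich covers to locally surjective families. So let $T'\in\mathcal S_{/T}$, and consider a Nisnevich cover of $T'^\circ$. For $y\in\widetilde{T'}$, one of its members has a section over $\cO_y^h[1/t]$, by \ref{num:RZ}(b). This section is defined over $W_y^\circ$, for some scheme $W_y$ \'etale over an admissible blow-up of $T'$. After refining the blow-up, $W_y$ has a section over a locally closed subscheme containing the image of $y$. The constructible topology of $\widetilde{T'}$ is compact, so the inverse images of finitely many of these subschemes cover it. The corresponding $W_y$ pull back to a Nisnevich cover of a single admissible blow-up, as required.

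\emph{$\A^1$-invariance.} The presheaf $(\A^1)^\an$ is $T'\mapsto\cO(T'^\circ)$. Scalar multiplication by $\A^1$ contracts it.

\emph{Stability.} The map $\PP^1\to(\PP^1)^\an$ is injective. It is locally surjective, since a map $T'^\circ\to\PP^1$ extends after an admissible blow-up. Hence $\Omega_{\PP^1}E^{n+1}(U)\simeq\map(U^\an,\Omega_{\PP^1}\Lambda^{n+1})\simeq E^n(U)$.

The presheaf $(T^\circ)^\an$ is final, so the unit of $\Lambda_T$ defines a map $\one\to E$. For $W$ smooth over $T$, the tautological maps $W\to(W^\circ)^\an$ define a map $j_*E\to\Lambda_T$. The composite
\[
j_*\one\to j_*E\to\Lambda_T\to j_*\one
\]
restricts on $T^\circ$ to the identity of $\one$. By adjunction it is the identity.
\end{proof}

\section{Purity for schemes of finite type}\label{sec:ft}

\subsection{}\label{num:setup}
Let $P=\A^d_{\Z[t]}$, and let $X\subset P$ be defined by a regular sequence $f_1,\dots,f_c$. Assume that $X$ is regular and that $X_0$ is a regular Cartier divisor. The scheme $P_N$ of Lemma~\ref{lm:closed} is an open subscheme of the blow-up of $(f,t^N)$, and
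\[
P_N=\{t^Nu_k=f_k,\ 1\leqslant k\leqslant c\}\subset\A^c_P.
\]
We have $(P_N)_0=\A^c_{X_0}$ and $P_N^\circ=P^\circ$. So $P_N$ and $(P_N)_0$ are both regular.

\begin{lemma}\label{lm:trace}
Take a tower over $P$ which dominates the blow-up of $(f,t^N)$. Let $\pi:O\to P_N$ be its restriction over $P_N$, with family of divisors $D$. There is a map $\pi_*\one_{O,D}\to\bL_{P_N}$ which is the identity over $P_N^\circ$.
\end{lemma}
\begin{proof}
Write $\operatorname{div}(t)=\sum a_iD_i$ with $a_i\geqslant1$. The scheme $O$ is projective over the affine scheme $P_N$. So there are a product $\PP$ of projective spaces over $\Z$, a closed immersion $O\to P_N\times\PP$, and line bundles $\mathcal L_i$ on $\PP$ which pull back to the $\cO(D_i)$.

Let $W\to\PP$ classify sections $s_i$ of the $\mathcal L_i$, together with an isomorphism $v:\bigotimes\mathcal L_i^{a_i}\simeq\cO$. Then $W$ is smooth over $\Z$, and the divisors $W_i=V(s_i)$ have strict normal crossings over $\Z$. The function $\tau=v(\prod s_i^{a_i})$ is a flat map $W\to\Spec\Z[t]$. It is smooth on $W^\circ=W\setminus\bigcup W_i$. The canonical sections define a $\Z[t]$-morphism $w:O\to W$ which pulls $W_i$ back to $D_i$. By \ref{num:log} and relative purity,
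\[
\one_{O,D}\simeq w^*j_*\one,\qquad\tau^!j_*\one\simeq j_*\one\otimes\Th(L_\tau).
\]

Put $P'=P_N\times_{\Z[t]}W$, with projections $\phi$ to $P_N$ and $\psi$ to $W$. We claim that $P'$ is regular. Where $t\ne0$ it is smooth over $P_N$. In general it is the hypersurface $t=\tau$ in the regular scheme $P_N\times_\Z W$. At a point with $t=0$, some $s_i$ vanishes. The subscheme $V(s_i,t-\tau)=(P_N)_0\times_\Z W_i$ is regular of codimension $2$, so $t-\tau$ is part of a regular system of parameters. This proves the claim.

By Lemma~\ref{lm:tower}(3), the local rings of $O$ are complete intersections. Since $P'$ is regular, the closed immersion $\iota=(\pi,w):O\to P'$ is therefore a regular immersion. Compose the purity transformation of $\iota$ with the exchange map $\psi^*\tau^!j_*\one\to\phi^!\bL_{P_N}$. We obtain
\[
\one_{O,D}\otimes\Th(L_\pi)\simeq\iota^*\psi^*\tau^!j_*\one\otimes\Th(L_\iota)\longrightarrow\iota^!\psi^*\tau^!j_*\one\longrightarrow\pi^!\bL_{P_N}.
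\]
Over $t\neq0$ this map is invertible, since there $\tau$ is smooth and $\iota$ is a section of $\phi$.

The class of $L_{P_N/P}$ in $K_0$ is zero. So by Lemma~\ref{lm:tower}(3), $[L_\pi]$ is a combination of monomial line bundles of total rank zero. By \ref{num:log}(c) we can remove the Thom twist. Adjunction then gives a map $\pi_*\one_{O,D}\to\bL_{P_N}$, whose restriction to $P_N^\circ=P^\circ$ is an automorphism $\theta$ of $\one$. By homotopy invariance, $\theta$ comes from $\Spec\Z[t^{\pm1}]$. Hence it extends to an automorphism of $\bL_{P_N}$, and we compose with the inverse of this automorphism.
\end{proof}

\begin{theorem}\label{thm:ft}
Let $i:Z\to X$ be a regular closed immersion of schemes of finite type over $\Z$, with $Z$ regular. Then $\one$ is $i$-pure.
\end{theorem}
\begin{proof}
The question is local near $Z$. By Lemma~\ref{lm:red}, it suffices to show that $\gamma=\gamma_X$ is invertible for $X$ as in \ref{num:setup}. Let $K\in\SH(X)$ be compact.

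\emph{Every map $K\to j_*\one$ lifts to $\bL_X$.} By Proposition~\ref{prop:section}, it lifts to $\Lambda_X$. By Lemma~\ref{lm:closed}, it lifts further to some $(\Lambda_{P_N})_{|X}$. Admissible ideals of $P_N$ extend to the blow-up of $(f,t^N)$. So by Theorem~\ref{thm:princ} and \ref{num:M}, the map lifts to $(\pi_*\one_{O,D})_{|X}$ for some $(O,D)$ as in Lemma~\ref{lm:trace}. A map to $j_*\one$ is determined by its restriction to $X^\circ$. Hence the canonical map $(\pi_*\one_{O,D})_{|X}\to j_*\one$ is the map of that lemma followed by $\gamma$.

\emph{If $a:K\to\bL_X$ satisfies $\gamma a=0$, then $a=0$.} The map $\gamma$ factors through the cofiber of $a$, which is compact. By the first part, we obtain an endomorphism $e$ of $\bL_X$ with $\gamma e=\gamma$ and $ea=0$. It suffices to show that $e$ is invertible, and this can be checked at the points of $X$ (\cite[Prop.~B.3]{BHoy}).

The map $\gamma$ is invertible on $X^\circ$. It is also invertible on $X_{\mathbb Q}$, because $t:X_{\mathbb Q}\to\A^1_{\mathbb Q}$ is smooth along $t=0$. So $e$ is the identity on both.

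Let $z\in X_0$ have positive residue characteristic. Purity for $\KGL$ (\cite[Thm.~13.6.3]{CD}) says that $\bL_X\otimes\KGL\to j_*\KGL$ is invertible. Hence $e\otimes\KGL$ is the identity. Write $e_{|z}$ as a $2\times2$ matrix, using $(\bL_X)_{|z}\simeq\one\oplus\one(-1)[-1]$. By Morel \cite{Mor}, the endomorphism ring of either summand is $GW(\kappa(z))$, and tensoring with $\KGL$ computes the rank. Since $\kappa(z)$ is not formally real, elements of rank zero are nilpotent. So the first diagonal entry, which has rank one, is a unit. Its Schur complement also has rank one and is a unit. Hence $e_{|z}$ is invertible.
\end{proof}

\section{Purity without finiteness assumptions}\label{sec:gen}

\subsection{}
We first compute the cohomology of a tube of radius $|t|$. No condition is imposed on the functions $g_k$ below, and the scheme $W$ may have arbitrary singularities.

\begin{proposition}\label{prop:tube}
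Let $S$ be a $\Z[t]$-scheme of finite type, let $g_1,\dots,g_m\in\cO(S)$, and put $W=V(t,g_1,\dots,g_m)$. Assume that $S_0$ is a regular Cartier divisor in a neighborhood of $W$. Let
\[
O=\{g_k=tu_k,\ 1\leqslant k\leqslant m\}\subset\A^m_S,
\]
and let $q:O_0=\A^m_W\to W$ be the projection. Then the canonical map $\bL_W\to q_*\Psi_O$ is invertible.
\end{proposition}
\begin{proof}
We may assume that $m\geqslant1$ and, after shrinking $S$, that $S_0$ is a regular Cartier divisor. By Theorem~\ref{thm:ft}, $\bL_W\simeq(\Psi_S)_{|W}$. The projection $\pi:O\to S$ is an isomorphism over $S^\circ$. On $O$, the cofiber of $j_!\one\to j_*\one$ is the direct image of $\Psi_O$. So it suffices to prove that
\begin{equation}\label{eq:van}
(\pi_*j_!\one)_{|W}=0.
\end{equation}

Let $p:\overline O\to S$ be the pullback of the blow-up of $0\in\A^{m+1}$ along $(t,g_1,\dots,g_m)$. It is closed in $\PP^m_S$, whose coordinates we denote by $x_0,\dots,x_m$. It is an isomorphism over $S\setminus W$. The scheme $O$ is the complement of the closed subscheme $h:H=\{x_0=0\}\to\overline O$.

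Let $M\in\SH(\overline O)$ be the extension by zero of $\one$ from $S\setminus W$. Then $M_{|O}=j_!\one$, and $(p_*M)_{|W}=0$ by proper base change. By localization, \eqref{eq:van} is equivalent to
\begin{equation}\label{eq:van2}
(p_*h_*h^!M)_{|W}=0.
\end{equation}

We now move $H$ in a family. With coordinates $\lambda_1,\dots,\lambda_m$ on $\A^m$, put
\[
\mathcal H=\Bigl\{x_0=\sum\lambda_kx_k\Bigr\}\subset\overline O\times\A^m,\qquad
\mathcal X=\Bigl\{t=\sum\lambda_kg_k\Bigr\}\subset S\times\A^m.
\]
The projection $e:\mathcal H\to\overline O$ is smooth, and its relative cotangent bundle is $\cO^m/\cO(-1)$. The bundle $\cO(-1)$ is trivial over $S\setminus W$, so $e^!M\simeq e^*M\langle m-1\rangle$. The projection $\rho:\mathcal H\to\mathcal X$ is proper. It is an isomorphism outside the closed subscheme $b:\A^m_W\to\mathcal X$. Hence
\[
\rho_*e^*M\simeq\operatorname{fib}(\one_{\mathcal X}\to b_*\one).
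\]
The locus $\lambda=0$ is $H$ in $\mathcal H$, and it is $\sigma:S_0\to\mathcal X$ in $\mathcal X$. So by base change, the object in \eqref{eq:van2} is a Tate twist of the fiber of the exchange map
\begin{equation}\label{eq:last}
(\sigma^!\one_{\mathcal X})_{|W}\longrightarrow0^!\one_{\A^m_W}.
\end{equation}

The ideal $(t-\sum\lambda_kg_k,\lambda_1,\dots,\lambda_m)$ equals $(t,\lambda_1,\dots,\lambda_m)$. So $\sigma$ is a regular closed immersion defined by the $\lambda_k$, and its source is regular. By Theorem~\ref{thm:ft}, the exchange map $(0^!\one_{\A^m_\Z})_{|S_0}\to\sigma^!\one_{\mathcal X}$ is invertible. Restrict it to $W$ and compose with \eqref{eq:last}. The result is the exchange map for $\A^m_W\to\A^m_\Z$, which is invertible by relative purity. So \eqref{eq:last} is invertible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Every object is pure for a smooth morphism, and purity transformations compose (\cite[\S4.3]{DJK}). So we may assume that $f$ is a regular closed immersion. A projective bundle over $Z$ is conormally regular by Lemma~\ref{lm:ascent}. By Lemmas~\ref{lm:red} and~\ref{lm:crit}, we may therefore assume that $X=\Spec R$, that $R$ is $t$-torsion-free, and that $A=R/t$ is conormally regular. We must show that
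\begin{equation}\label{eq:goal}
\Hom(K,\bL_A)\longrightarrow\Hom(K,\Psi_R)
\end{equation}
is bijective for every compact $K\in\SH(A)$.

Write $R=\cO/J$ with $\cO$ a polynomial ring over $\Z[t]$, and put $R'=\cO+J[1/t]\subset\cO[1/t]$. The surjection $R'\to R$ has the $t$-divisible kernel $J[1/t]$. So $\Psi_{R'}\simeq\Psi_R$ by Lemma~\ref{lm:milnor}. The ring $R'$ is the filtered union of the rings
\[
C=\cO_0[J_0/t^N],
\]
where $\cO_0\subset\cO$ is a chart on finitely many of the variables and $N\geqslant1$. By continuity, $\Psi_R$ is the colimit of the pullbacks of the $\Psi_C$. Likewise $A$ is the colimit of the rings $\cO_0/I_0$, and there are maps $\cO_0/I_0\to C/t$. In particular $K$ comes from a compact object $K_0$ over some $\cO_0/I_0$. We also write $K_0$ for its pullbacks.

Fix such a ring $C$, and apply Proposition~\ref{prop:approx} to $\cO_0$ and $N$. Put $B=\cO_1/(f)$ and $W=\Spec\cO_1/I_1$. Let $g_1,\dots,g_m$ generate $J_1$, and let $B'$ be the $B$-subalgebra of $B[1/t]$ generated by the $g_k/t$. Since $J_0\subset(f)+I_1^N$, the map $C\to R$ factors as
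\[
C\longrightarrow B'\longrightarrow R.
\]
The elements $t,f_1,\dots,f_c$ are independent along $W$, so Proposition~\ref{prop:tube} applies to $S=\Spec B$. The scheme $\Spec B'$ is closed in the scheme $O$ of that proposition and contains $O^\circ$. So $\Psi_O$ is the direct image of $\Psi_{B'}$. By adjunction, the canonical map
\begin{equation}\label{eq:key}
\Hom_{\SH(W)}(K_0,\bL_W)\longrightarrow\Hom_{\SH(B'/t)}(K_0,\Psi_{B'})
\end{equation}
is bijective.

A map $K\to\Psi_R$ comes from a map $K_0\to\Psi_C$ for some $C$, hence from a map $K_0\to\Psi_{B'}$. By \eqref{eq:key} it comes from a map $K_0\to\bL_W$. Pulling back to $A$ shows that \eqref{eq:goal} is surjective.

An element of the kernel of \eqref{eq:goal} comes from a map $K_0\to\bL_{\cO_0/I_0}$ whose image in $\Hom(K_0,\Psi_C)$ is zero, for some $C$. By \eqref{eq:key} this map is zero over $W$, and hence over $A$. So \eqref{eq:goal} is injective.\qed

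\subsection{Proof of Corollary~\ref{cor:main}}
The map \eqref{eq:pur} for $E$ is obtained from the one for $\one$ by tensoring with $i^*E$ and composing with $i^*E\otimes i^!\one\to i^!E$. The latter map is invertible for dualizable $E$, and both of its sides preserve colimits. The spectra $\mathbf{MGL}$ and $\KGL$ are cellular by \cite{DI}, and so is $\mathbf H\Z$ by \cite[Thm.~7.2]{BH}. This proves (1).

For (2), fix $q$ and take $r\geqslant\max(q,c)$. By \cite[Thm.~1.1]{BEM}, on any $\Z[1/n]$-scheme the cohomology represented by $\mathbf H\Z/n$ in weight $r$ maps to \'etale cohomology with coefficients in $\mu_n^{\otimes r}$, and this map is bijective in degrees $\leqslant r$. So purity for $\mathbf H\Z/n$ gives isomorphisms
\[
H^q_{Z\times_XU}(U,\mu_n^{\otimes r})\simeq H^{q-2c}(Z\times_XU,\mu_n^{\otimes(r-c)}),
\]
natural in the \'etale $X$-scheme $U$. It remains to sheafify and untwist.\qed

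\begin{example}\label{ex:ML}
Condition (R2) says that $H_2(L_{\kappa(x)/A})=0$; vanishing conditions of this kind are studied under the name of formal regularity in \cite{ABM}. It does not suffice for purity, even when $N_A$ is flat.

Let $V$ be the perfection of $\mathbb F_p[\pi]_{(\pi)}$, with maximal ideal $\mathfrak m=\mathfrak m^2$. Let $R=V\times_{\mathbb F_p}\mathbb F_p[s]$ be obtained by gluing the closed point of $V$ to $s=0$. Then $t=(\pi,s)$ is a nonzerodivisor, and $A=R/t\simeq V/\pi\mathfrak m$. The ring $A$ is a filtered colimit of quotients of $V$ by nonzerodivisors, so $N_A$ is flat by \eqref{eq:JZ}. Since $\pi\mathfrak m\otimes_V\mathbb F_p=0$, the map $N_V\otimes\mathbb F_p\to N_A\otimes\mathbb F_p$ is surjective. Hence (R2) for $V$ implies (R2) for $A$.

However, $\Spec R$ is connected while $\Spec R[1/t]$ is not. So $H^1_{\Spec A}(\Spec R,\Z/\ell)\neq0$ for a prime $\ell\neq p$. The proof of Corollary~\ref{cor:main} then shows that $\one$ is not pure for $\Spec A\to\Spec R$.
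\end{example}

\end{document}
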